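\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Convex rates in non-convex problems]
{Hidden Convexity of Analytic Objectives:\\
the Sharp Noise Floor of Stochastic Gradient Descent\\
and Acceleration in Non-Convex Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real-analytic function $f$, and more generally every locally Lipschitz subanalytic function, has a potential $\psi$ that can replace the squared distance to a solution in the analysis of gradient methods.
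It satisfies $\ip{\nabla\psi}{\nabla f}=f\log(1/|f|)+O(|f|)$, and its curvature at scale $r$ is at most $\log(1/r)+O(1)$.
The two logarithms cancel, so the rates and even the constants of convex optimization carry over.
Near any set of local minimizers of an analytic function, however singular, the truncated time average of the excess loss of stochastic gradient descent (SGD) is asymptotically at most $\gamma\sigma^2/4$, where $\gamma$ is the step-size and $\sigma^2$ the noise variance.
This is exactly the value for a quadratic.
Moreover, on any analytic function with bounded sublevel sets, Nesterov's method with its classical momentum, a small constant step and no restarts converges to a critical point, and its excess loss is at most $o(1/n^2)$.
\end{abstract}

\maketitle

\section{Introduction}

The analysis of SGD on a convex function $f$ rests on one inequality: the potential $\psi(x)=\frac12|x-x^*|^2$ has curvature $1$ and satisfies $\ip{\nabla\psi}{\nabla f}\ge f-f^*$.
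Mertikopoulos, Hallak, Kavis and Cevher \cite{MHKC} studied SGD without convexity, and asked how its speed near local minima depends on the step-size $\gamma_n$.
They obtained an error of order $\gamma_n$ at minimizers with a positive-definite Hessian, where $f$ is locally convex.
The minimizers of overparametrized models are not of this kind. They form continua, often with singularities, and the distance to them need not decrease along the gradient flow.
This leaves three questions.
\begin{enumerate}
\item[(Q1)] Does the convex inequality have a counterpart at an \emph{arbitrary} minimizer?
\item[(Q2)] How large is the error of SGD there?
\item[(Q3)] Does momentum accelerate convergence there, as it does in convex problems?
\end{enumerate}

\para{On (Q1):}
It does, for every locally Lipschitz subanalytic function.
Theorem~\ref{thm:euler} gives a potential for which both the curvature and the rate of decrease are multiplied by a logarithm, each with leading coefficient $1$.
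The dimension and the singularities of $f$ affect only lower-order terms.

\para{On (Q2):}
For a smooth objective, the error is no larger than at a non-degenerate minimizer.
If $\gamma_n\propto n^{-p}$ with $p\le1/2$, the truncated time average of $(f(X_n)-f^*)/\gamma_n$ is asymptotically at most $\sigma^2/4$ on almost every run that converges to local minimizers (Theorem~\ref{thm:sgd}).
In particular, $p=1/2$ gives the convex rate $O(1/\sqrt n)$ for all but an arbitrarily small fraction of the iterates.
For non-smooth objectives we get the sharp constant of the convex subgradient method.

\para{On (Q3):}
Yes. On analytic functions, Nesterov's method with a small step converges to a point $x_\infty$, and $f(x_n)-f(x_\infty)\le Cn^{-\mu}$ for some $\mu>2$ (Theorem~\ref{thm:nag}).
For gradient descent, no exponent larger than $1$ is valid on this whole class.

\para{Related work.}
Rates near manifolds of minimizers that are non-degenerate in the normal directions were obtained in \cite{FGJ}, and scaling limits at flat minima are studied in \cite{ZMM}.
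For general analytic objectives, the standard tool is the \L ojasiewicz inequality $|\nabla f|\ge c|f-f^*|^\theta$ with $\theta\in[1/2,1)$; see \cite{Tad,DK}.
With $f$ itself as the Lyapunov function, it gives a noise floor of order $\gamma^{1/(2\theta)}$ and, after tuning, the rate $n^{-1/(4\theta-1)}$ \cite{FEHK,WKAD,Weg}.
As $\theta\to1$ these deteriorate to $\sqrt\gamma$ and $n^{-1/3}$, whereas our bounds do not involve $\theta$.
For Gibbs measures, Watanabe's theory \cite{Wat} shows that singularities can only lower the mean energy at low temperature.
Theorem~\ref{thm:sgd} proves the corresponding statement for arbitrary state-dependent noise, where no invariant density is available.

The $O(1/n^2)$ rate of Nesterov's method \cite{Nes} is classical for convex functions; convergence of its iterates with the classical parameters was proved recently \cite{JR,BFN}.
Without convexity, convergence is known when the momentum stays away from $1$ \cite{OCBP} or the method is safeguarded \cite{LL}.
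Acceleration is known under quasar-convexity \cite{HSS} and related geometric conditions \cite{GW}.
For the continuous-time system with vanishing damping, see \cite{CEG}.
We know of no earlier acceleration result for all analytic functions.

Our construction builds on Lipschitz stratifications \cite{Mos,Par}, which were applied to subgradient methods in \cite{LS,CS}.
Palamodov \cite{Pal} used resolution of singularities to construct Euler-type vector fields in order to prove instability of mechanical equilibria.
The approximate additivity of $s\log(1/|s|)$ is familiar from the work of Kalton and Peck \cite{KP}.
The new point here is that an Euler field can be chosen to be a gradient, with a sharp upper bound on its derivative.

\para{Notation.}
We write $|\cdot|$ for Euclidean and operator norms.
For a scalar or a vector $z$ we set
\[
h(z)=z\log(1/|z|),\qquad h(0)=0 .
\]
The letters $c,C$ denote positive constants that may change from line to line.

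\section{Problem setup and assumptions}

\subsection{Problem setup}
We minimize a function $f\colon\R^d\to\R$ subject to one hypothesis.

\begin{assumption}\label{asm:f}
$f$ is locally Lipschitz and subanalytic.
\end{assumption}

This covers all real-analytic functions \cite{BM}, as well as the usual empirical risks of networks with analytic or ReLU activations.
We write $\partial f$ for the Clarke subdifferential.
Our proofs use it only through the projection formula (F2) of Appendix~\ref{app:geo}.
It may therefore be replaced by any locally bounded subanalytic conservative field, such as the one computed by backpropagation \cite{BP}.

\subsection{Assumptions on the oracle}
Fix a compact set $Q\subset\R^d$ and a filtration $(\F_n)$.
At an $\F_n$-measurable point $X_n$, the oracle returns an $\F_{n+1}$-measurable vector $V_n$.

\begin{assumption}\label{asm:noise}
Whenever $X_n\in Q$, we have $v_n:=\E[V_n\mid\F_n]\in\partial f(X_n)$, and we are in one of two fixed settings:
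\begin{enumerate}
\item[(a)] \emph{Smooth:} $\nabla f$ is locally Lipschitz and $\E[|V_n-v_n|^2\mid\F_n]\le\sigma^2$. We then set $\nu=\sigma^2/4$.
\item[(b)] \emph{Non-smooth:} $\E[|V_n|^2\mid\F_n]\le G^2$. We then set $\nu=G^2/2$.
\end{enumerate}
\end{assumption}

The noise may be degenerate, and it may depend on the whole past.

\subsection{The algorithms}
Stochastic gradient descent is the recursion
\begin{equation}\tag{SGD}\label{SGD}
X_{n+1}=X_n-\gamma_nV_n .
\end{equation}
Nesterov's accelerated gradient method starts from $x_0=x_1$ and sets
\begin{equation}\tag{NAG}\label{NAG}
y_n=x_n+\beta_n(x_n-x_{n-1}),\qquad x_{n+1}=y_n-\gamma\nabla f(y_n).
\end{equation}

\section{Euler potentials}\label{sec:euler}

For a monomial $f(x)=\prod_ix_i^{k_i}$, the gradient field $\xi(x)=(h(x_1),\dots,h(x_d))$ satisfies the Euler-type identity $\ip{\xi}{\nabla f}=h(f)$, whatever the exponents.
Our main theorem extends this to every function in our class.

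\begin{theorem}\label{thm:euler}
Let Assumption~\ref{asm:f} hold, let $Q$ be compact and let $b\in\R$.
There are a compactly supported $C^1$ function $\psi\colon\R^d\to\R$ and a constant $C$ such that
\[
\big|\ip{\nabla\psi(x)}{v}-h(f(x)-b)\big|\le C|f(x)-b|
\qquad\text{for all }x\in Q,\ v\in\partial f(x),
\]
and, for all $x\in\R^d$ and $0<|z|\le1$,
\[
-C|z|^2\le\psi(x+z)-\psi(x)-\ip{\nabla\psi(x)}{z}\le\tfrac12|z|^2\big(\log(1/|z|)+C\big).
\]
\end{theorem}

We prove a more precise statement, in which $\nabla\psi$ can also be made small.

\begin{proposition}\label{prop:euler}
In the setting of Theorem~\ref{thm:euler}, there is a constant $C$ with the following property.
For every $\varrho\in(0,1/2]$, writing $L=\log(1/\varrho)$, there is a compactly supported $C^1$ function $\psi$ such that
\begin{align}
|\nabla\psi(x)|&\le CL\varrho &&(x\in\R^d),\label{eq:size}\\
|\nabla\psi(x+z)-\nabla\psi(x)-A(x,r)z|&\le CLr &&(x\in\R^d,\ |z|\le r\le1),\label{eq:incr}\\
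\big|\ip{\nabla\psi(x)}{v}-h(f(x)-b)\big|&\le CL|f(x)-b| &&(x\in Q,\ v\in\partial f(x)),\label{eq:euler}
\end{align}
where the $A(x,r)$ are symmetric matrices with $0\preceq A(x,r)\preceq\log(1/r)I$.
\end{proposition}

Theorem~\ref{thm:euler} follows by taking $\varrho=1/2$ and integrating \eqref{eq:incr} along $[x,x+z]$ with $r=|z|$.
The full proof of the proposition occupies Appendices~\ref{app:geo} and~\ref{app:pot}. It has four steps.
\begin{enumerate}
\item[1.] We stratify $Q$ so that tangent vectors extend to Lipschitz fields along which the derivative of $f$ is $O(|f-b|)$.
\item[2.] Using resolution of singularities, we move any bounded number of points within their strata so that each difference $z$ of two points has velocity $h(z)+O(|z|)$, and likewise for the values of $f-b$.
\item[3.] We write down a logarithmically weighted sum of squared distances to the strata. It satisfies \eqref{eq:incr}.
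\item[4.] Comparison with the motions of Step 2 shows that a $C^{1,1}$ correction makes its gradient tangent to all strata. The same comparison then gives \eqref{eq:euler}.
\end{enumerate}

In applications we smooth $\psi$.
Fix an even smooth probability density $\varphi$ supported in the unit ball, and put $\varphi_r=r^{-d}\varphi(\cdot/r)$ and $\psi_r=\psi*\varphi_r$ for $r\le1$.
Convolution with $\varphi_r$ preserves affine maps, so \eqref{eq:size} and \eqref{eq:incr} give
\begin{equation}\label{eq:moll}
|\nabla\psi_r|\le CL\varrho,\qquad
|\nabla\psi_r-\nabla\psi|\le CLr,\qquad
|\nabla^2\psi_r|\le\log(1/r)+CL .
\end{equation}

\section{Convergence analysis}

\subsection{A descent inequality}
Fix a value $f^*$ and write $\Delta_n=f(X_n)-f^*$.

\begin{proposition}\label{prop:descent}
Under Assumptions~\ref{asm:f} and~\ref{asm:noise} there is a constant $C$ with the following property.
For every small enough $\bar\gamma>0$ there is a function $\Phi$ with $|\Phi|+|\nabla\Phi|\le C$ such that, whenever $X_n\in Q$ and $\gamma_n\le\bar\gamma$,
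\begin{equation}\label{eq:descent}
\E[\Phi(X_{n+1})\mid\F_n]\le\Phi(X_n)-\gamma_n\big[h(\Delta_n)-C|\Delta_n|\big]
+\gamma_n\bar\gamma\big[\nu\log(1/\bar\gamma)+C\big].
\end{equation}
\end{proposition}

\begin{proof}
Take $\psi$ from Proposition~\ref{prop:euler} with $b=f^*$ and $\varrho=1/2$.
In setting (b), let $\Phi=\psi_{\bar\gamma}$.
By \eqref{eq:euler} and \eqref{eq:moll}, $\ip{\nabla\Phi(X_n)}{v_n}\ge h(\Delta_n)-C|\Delta_n|-C\bar\gamma$.
The second-order Taylor term has conditional mean at most $\frac12\gamma_n^2G^2(\log(1/\bar\gamma)+C)$, which proves the claim.

In setting (a), let $\Phi=\psi_{\sqrt{\bar\gamma}}+\tilde f$, where $\tilde f$ is a compactly supported $C^{1,1}$ function equal to $f$ near $Q$. Then
\[
\ip{\nabla\Phi(X_n)}{v_n}\ge h(\Delta_n)-C|\Delta_n|-C\sqrt{\bar\gamma}\,|v_n|+|v_n|^2
\ge h(\Delta_n)-C|\Delta_n|-C\bar\gamma+\tfrac12|v_n|^2 .
\]
The second-order term has conditional mean at most $\frac12\gamma_n^2(\frac12\log(1/\bar\gamma)+C)(\sigma^2+|v_n|^2)$.
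For small $\bar\gamma$, the part involving $|v_n|^2$ is absorbed by $\frac12\gamma_n|v_n|^2$.
\end{proof}

\subsection{Rate of convergence of SGD}
Let $\mathcal E$ be the event that $\Delta_n\to0$ and that, for all large $n$, $X_n\in Q$ and $\Delta_n\ge0$.
It occurs whenever $X_n$ converges to a compact set of local minimizers with value $f^*$ in the interior of $Q$.
Convergence to a single point is not needed.

\begin{theorem}\label{thm:sgd}
Let Assumptions~\ref{asm:f} and~\ref{asm:noise} hold.
\begin{enumerate}
\item If $\gamma_n=\gamma/n^p$ with $\gamma>0$ and $p\in(0,1/2]$, then almost surely on $\mathcal E$,
\begin{equation}\label{eq:floor}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\min\Big\{\frac{f(X_n)-f^*}{\gamma_n},\ \log n\Big\}\le\nu .
\end{equation}
Hence, for every $K>0$, the set $\{n:f(X_n)-f^*>K\gamma_n\}$ has upper density at most $\nu/K$.
\item There are $\bar\Delta,C>0$ such that the following holds.
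Let $\gamma_n\equiv\gamma$ be small, and let $\tau$ be the first time that $X_n\notin Q$ or $\Delta_n\notin[0,\bar\Delta]$.
Then, for all $N$,
\[
\frac1N\sum_{n=1}^N\E\big[\min\{\Delta_n,\gamma\log(1/\gamma)\}\,\mathbf 1_{n<\tau}\big]
\le(\nu+o(1))\gamma+\frac{C}{\gamma N\log(1/\gamma)},
\]
where $o(1)\to0$ as $\gamma\to0$, uniformly in $N$.
\end{enumerate}
\end{theorem}

\begin{proof}
With $C$ as in \eqref{eq:descent}, put $\bar\Delta=e^{-1-C}$.
The function $h(s)-Cs$ is concave and increasing on $[0,\bar\Delta]$, so
\begin{equation}\label{eq:trunc}
h(s)-Cs\ge\min\{s,\eps\}\,(\log(1/\eps)-C)\qquad\text{for }s\in[0,\bar\Delta],\ \eps\in(0,\bar\Delta].
\end{equation}
Part (2) follows by summing \eqref{eq:descent} over $n\le\min\{N,\tau-1\}$, taking expectations, and using \eqref{eq:trunc} with $\eps=\gamma\log(1/\gamma)$.

For part (1), fix $\lambda>1$ and let $N_j=\lceil\lambda^j\rceil$ and $I_j=\{N_j,\dots,N_{j+1}-1\}$, for large $j$.
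Let $\Phi_j$ be given by Proposition~\ref{prop:descent} for $\bar\gamma_j=\gamma_{N_j}$. Set
\[
M_j=\sum_{n\in I_j}\mathbf 1_{X_n\in Q}\big(\Phi_j(X_{n+1})-\E[\Phi_j(X_{n+1})\mid\F_n]\big),
\qquad D_j=\bar\gamma_j^2|I_j|\log(1/\bar\gamma_j).
\]
The $\Phi_j$ are uniformly Lipschitz, so $\E M_j^2\le C\bar\gamma_j^2|I_j|$.
Since $p\le1/2$, we have $\bar\gamma_j^2|I_j|\ge c$.
Thus $D_j\to\infty$ and $\E(M_j/D_j)^2\le C/j^2$, and so $M_j/D_j\to0$ almost surely.

On $\mathcal E$, sum \eqref{eq:descent} over $I_j$ and use \eqref{eq:trunc} with $\eps_j=\bar\gamma_j\log N_{j+1}$.
The $\Phi_j$ are uniformly bounded and $\log(1/\eps_j)\sim\log(1/\bar\gamma_j)$, so
\[
\sum_{n\in I_j}\gamma_n^2\min\{\Delta_n/\gamma_n,\log n\}
\le\sum_{n\in I_j}\gamma_n\min\{\Delta_n,\eps_j\}\le(\nu+o(1))\,\bar\gamma_j^2|I_j| .
\]
The average over $I_j$ of the terms in \eqref{eq:floor} is therefore at most $\lambda^{2p}\nu+o(1)$.
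These terms are eventually non-negative, so the left side of \eqref{eq:floor} is at most $\lambda^{1+2p}\nu$.
Now let $\lambda\downarrow1$ along a sequence.
\end{proof}

Theorem~\ref{thm:sgd} controls most iterates, not every iterate.
Under second-moment assumptions alone, almost sure rates for every iterate can be slower than $n^{-1/2}$ even in convex problems \cite{OPW}.

\subsection{Acceleration}
The next result is global, and it assumes nothing about the limit.

\begin{theorem}\label{thm:nag}
Let $f$ be real-analytic, and suppose that $\{f\le f(x_1)+\eta\}$ is bounded for some $\eta>0$.
Let $\beta_n\in[0,1]$ satisfy $n(1-\beta_n)\to\alpha\in(2,\infty)$.
Then, for every small enough $\gamma>0$, the sequence \eqref{NAG} has finite length and converges to a critical point $x_\infty$.
Moreover, there are $\mu>2$ and $C$ such that
\[
f(x_n)-f(x_\infty)\le\frac{C}{n^{\mu}},\qquad
\sum_{k\ge n}|\nabla f(y_k)|^2\le\frac{C}{n^{\mu}},\qquad
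|x_n-x_\infty|\le\frac{C}{n^{\mu/2-1}} .
\]
\end{theorem}

The classical choice $\beta_n=(n-1)/(n+2)$ has $\alpha=3$, so it is covered.

The proof, given in Appendix~\ref{app:nag}, is a virial argument.
At energy level $\eps$, smoothing $\psi$ at scale $\sqrt\eps$ and dividing by $\log(1/\eps)$ gives a potential with curvature about $1/2$.
This forces the kinetic energy to be, on average, at least about half of the total energy.
Friction then removes energy at the rate $n^{-\alpha}$, down to a level that is polynomially smaller than $n^{-2}$.
The sharp constant in Theorem~\ref{thm:euler} is what makes the threshold for $\alpha$ independent of $f$.

\section{Examples}

\para{Both constants in Theorem~\ref{thm:sgd} are optimal.}
Take $f(x)=x^2/2$ with independent symmetric noise $\pm\sigma$.
The moment recursions give $\E X_n^2/\gamma_n\to\sigma^2/2$ and $\E X_n^4=O(\gamma_n^2)$.
The averages in \eqref{eq:floor} are thus uniformly integrable, and their means tend to $\sigma^2/4$.

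Next take $f(x)=|x|$ with exact subgradients $\pm1$.
Then $X_n=O(\gamma_n)$ and $X_{n+1}^2=X_n^2-2\gamma_n|X_n|+\gamma_n^2$.
Dividing by $\gamma_n^2$ and summing shows that the averages tend to $1/2=G^2/2$.

\para{The Euclidean distance does not work.}
The function $f(x,y)=(y-x^2)^2+x^{10}$ has its only minimizer at the origin.
On the curve $y=\frac32x^2$ we have $\ip{(x,y)}{\nabla f}=-\frac12x^4+10x^{10}$, which is negative for small $x\neq0$.
So $f$ is not quasar-convex in any neighborhood of its minimizer.
Its \L ojasiewicz exponent is at least $9/10$, so the rate $n^{-1/(4\theta-1)}$ is at best $n^{-5/13}$.
Theorem~\ref{thm:sgd} gives $n^{-1/2}$ for most iterates.

\para{Gradient descent is slower.}
On $f(x)=x^{2k}$ with $k\ge2$, gradient descent with a small step has $f(x_n)\asymp n^{-k/(k-1)}$.
This exponent tends to $1$ as $k\to\infty$, while the exponent in Theorem~\ref{thm:nag} always exceeds $2$.

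\section{Concluding remarks}

To leading order, singularities of an analytic objective neither raise the noise floor of SGD nor prevent acceleration.
The limitation of our results is that the lower-order constants come from stratification and resolution of singularities.
We have no useful bounds on them, and hence none on the time needed to reach the asymptotic regime.
Theorem~\ref{thm:nag} also uses exact gradients; we have not treated momentum with persistent noise.

\appendix

\section{Geometric preliminaries}\label{app:geo}

In this appendix and the next, $b=0$ and $Q$ is a closed ball of diameter $1$.
This loses no generality: enlarging $Q$ only strengthens Proposition~\ref{prop:euler}, and rescaling changes $\log(1/r)$ by a constant.

\subsection{Results used}
\emph{Definable} means globally subanalytic. The restriction of $f$ to any ball is definable.
\begin{enumerate}
\item[(F1)] Definable sets form an o-minimal structure \cite{DM}.
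We use $C^2$ cell decomposition, definable choice, uniform bounds on finite fibers, and the fact that $\dim(\overline S\setminus S)<\dim S$.

\item[(F2)] \emph{Projection formula} \cite{BDLS}.
There is a finite definable partition of $Q$ into $C^2$ manifolds $S$ on which $f$ is $C^1$, such that $\ip ve=d(f|_S)(x)e$ for all $x\in S$, $v\in\partial f(x)$ and $e\in T_xS$.

\item[(F3)] \emph{Preparation} \cite{Par,DS}.
Let $g(\lambda,t)$ be definable, with $t\in\R$.
Its domain is a finite union of definable sets on each of which $g=a(\lambda)|t-\vartheta(\lambda)|^qU(\lambda,t)$, with $a,\vartheta$ definable, $q\in\mathbb Q$ and $1/2\le U\le2$.

\item[(F4)] \emph{Resolution} \cite[Theorem 0.1 and Corollary 4.9]{BM}.
Every compact subanalytic subset of $\R^n$ is the image of a compact analytic manifold under an analytic map $\pi$ with the following property.
Near each point there are coordinates in which every component of $\pi$ is either zero or a monomial times a non-vanishing analytic function.

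\item[(F5)] \emph{Lipschitz selection} \cite[Theorem 1.1]{FS}.
Attach a non-empty compact convex set $\Gamma(x)\subset\R^d$ to each point $x$ of a metric space.
If every set of at most $2^d$ points admits an $M$-Lipschitz selection of $\Gamma$, then the whole space admits a $C_dM$-Lipschitz selection.

\item[(F6)] \emph{Whitney extension} \cite[Chapter VI]{Ste}.
Let $F\subset\R^d$ be closed. Let $\zeta\colon F\to\R^d$ be $M$-Lipschitz, with $|\zeta|\le M$ and $|\ip{\zeta(y)}{y'-y}|\le M|y'-y|^2$ for $y,y'\in F$.
Then there is a function $\chi$ on $\R^d$ with a $C_dM$-Lipschitz gradient such that $\chi=0$ and $\nabla\chi=\zeta$ on $F$.
\end{enumerate}

We record a standard consequence of (F3).

\begin{lemma}\label{lem:der}
Let $g(\lambda,t)$ be definable.
There are a constant $C$ and a definable family of finite sets $\Sigma_\lambda\subset\R$, of bounded cardinality, such that $g(\lambda,\cdot)$ is $C^1$ on its domain minus $\Sigma_\lambda$ and satisfies there
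\[
|\partial_tg(\lambda,t)|\le C|g(\lambda,t)|/\dist(t,\Sigma_\lambda).
\]
\end{lemma}

\begin{proof}
Apply (F3) to $g$ and to $\partial_tg$.
Let $\Sigma_\lambda$ consist of the centers $\vartheta(\lambda)$, the boundary points of the fibers of all pieces, and the points where $g(\lambda,\cdot)$ is not $C^1$.
Put $s=\dist(t,\Sigma_\lambda)$.
On $[t,t+s/2]$, both functions keep their sign and vary by a bounded factor.
Hence $s|\partial_tg(\lambda,t)|\le C|g(\lambda,t+s/2)-g(\lambda,t)|\le C|g(\lambda,t)|$.
\end{proof}

\subsection{A stratification adapted to the objective}
Consider a partition of $Q$ into manifolds $S_1,\dots,S_m$ that refines the one in (F2).
Let $T_x$ be the tangent space at $x$ of the stratum containing $x$.
Let $P_x$ be the orthogonal projector onto $T_x$, and put $N_x=I-P_x$.
For $e\in T_x$, write $Df(x)e$ for the derivative of $f$ along the stratum. It equals $\ip ve$ for every $v\in\partial f(x)$.

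A field $g\colon Q\to\R^d$ is \emph{tangent} if $g(x)\in T_x$ for all $x$.
For such a field, $\|g\|$ denotes the least $M$ such that $g$ is $M$-Lipschitz and $|Df(x)g(x)|\le M|f(x)|$ on $Q$.
Finally, put
\[
F_i=S_1\cup\dots\cup S_i,\qquad\rho_i=\min\{1,\dist(\cdot,F_i)\},\qquad\rho_0=1,
\]
and write $\rho(y)=\rho_{i-1}(y)$ for $y\in S_i$.
The next lemma is a variant of Lipschitz stratification \cite{Mos,Par} that also controls $f$.

\begin{lemma}\label{lem:strat}
There is such a definable partition in which $S_1$ is a point, every $F_i$ is closed, and the following hold.
\begin{enumerate}
\item[(S1)] Each $S_i$ is a point or the graph of a $C^2$ map $\phi$ over an open subset of a coordinate subspace.
If $y=(u,\phi(u))\in S_i$, then $\phi$ is defined on $B(u,c\rho(y))$, and there $|D\phi|\le C$ and $|D^2\phi|\le C/\rho(y)$.
\item[(S2)] For every $y\in Q$ and $e\in T_y$ there is a tangent field $g$ with $g(y)=e$ and $\|g\|\le C|e|/\rho(y)$.
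\end{enumerate}
\end{lemma}

\begin{proof}
We construct closed definable sets $Q=Y_d\supset\dots\supset Y_0$ with $\dim Y_k\le k$, and split each $Y_k\setminus Y_{k-1}$ into $k$-dimensional strata with frontier in $Y_{k-1}$.
The points of $Y_0$ are the remaining strata, and we list all strata in order of dimension.

Suppose that $Y_k$, with $k\ge1$, and the strata outside it are given.
Partition $Y_k$ into definable $C^2$ manifolds, compatibly with (F2), so that each $k$-dimensional piece is a graph with bounded derivative.
To do so, sort points by the coordinate $k$-plane onto which the tangent space projects with the largest Jacobian, and apply cell decomposition.
For now, $T_x$ refers to this provisional partition of $Q$.

Fix a $k$-dimensional piece $\{y(u)=(u,\phi(u)):u\in U\}$ and one coordinate $t$ of $u$.
For $u\in U$, $M>0$ and $x\in Q$, consider the compact convex set
\[
\Gamma_{u,M}(x)=\big\{w\in T_x:\ |w-\partial_ty(u)|\le M|x-y(u)|,\ \ |Df(x)w|\le M|f(x)|\big\}.
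\]
Let $M^*(u)\in[0,\infty]$ be the infimum of those $M$ for which every $2^d$-tuple of points admits an $M$-Lipschitz selection of $\Gamma_{u,M}$.
This function is definable.

Let $M$ be any definable function of $u$, and possibly of one further parameter, with $0<M<M^*(u)$ on its domain.
Let $\lambda$ collect all variables other than $t$.
Choose definably a tuple $(x_a(\lambda,t))_a$ that admits no $M$-Lipschitz selection.
Apply Lemma~\ref{lem:der} to $f(x_a)$ and to the coordinates of $x_a-x_{a'}$ and $x_a-y$.
Add to $\Sigma_\lambda$ the points where some $x_a$ changes piece.
Off $\Sigma_\lambda$, the vectors $\partial_tx_a$ lie in $T_{x_a}$, and they form a selection with constant $C/\dist(t,\Sigma_\lambda)$.
By the choice of the tuple,
\begin{equation}\label{eq:M}
M\le C/\dist(t,\Sigma_\lambda).
\end{equation}

First apply this on $\{M^*=\infty\}$, with $M$ itself as the further parameter.
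This set meets each line in the direction $t$ in a set of measure at most $C/M$, for every $M$. So it has dimension less than $k$.
Next apply \eqref{eq:M} with $M=M^*/2$ on $\{0<M^*<\infty\}$.
Do this for every coordinate $t$, and also apply Lemma~\ref{lem:der} to the entries of $D\phi$.
We obtain a closed definable set $\Sigma\subset\R^k$ of dimension less than $k$ such that, for every coordinate,
\[
M^*(u)+|D^2\phi(u)|\le C/\dist(u,\Sigma)\qquad(u\in U\setminus\Sigma).
\]

Let $Y_{k-1}$ be the closure of the union of the lower-dimensional pieces, the frontiers of the $k$-dimensional pieces, and the sets $y(U\cap\Sigma)$.
The new strata are the $k$-dimensional pieces minus $Y_{k-1}$.
Let $y=y(u)$ belong to one of them, and put $R=\dist(y,Y_{k-1})\ge\rho(y)$.
Since $D\phi$ is bounded, the ball $B(u,cR)$ lies in the base of that stratum, and so it misses $\Sigma$.
This gives (S1), with a smaller $c$, and it gives $M^*(u)<C/R$.

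By (F5), the sets $\Gamma_{u,C/R}$ have a selection $g$ on $Q$ with Lipschitz constant $O(1/R)$, and necessarily $g(y)=\partial_ty(u)$.
Multiply $g$ by $\max\{0,1-|x-y|/R\}$.
The product vanishes on $Y_{k-1}$, so it is tangent however $Y_{k-1}$ is partitioned later. Its norm is $O(1/R)$.
Linear combinations over the coordinates $t$ give (S2).
\end{proof}

We will use three consequences.
Evaluating the field in (S2) at $x$ gives
\begin{equation}\label{eq:angle}
|N_xP_y|\le C|x-y|/\rho(y)\qquad(x,y\in Q).
\end{equation}
By (S1), for $y,y'$ in the same stratum,
\begin{equation}\label{eq:curv}
|N_y-N_{y'}|\le C|y-y'|/\rho(y),\qquad|N_y(y'-y)|\le C|y-y'|^2/\rho(y).
\end{equation}
(Both bounds are trivial when $|y-y'|\ge c\rho(y)$.)
Finally, let $d_i=\dist(\cdot,S_i)$.
By (S1) and the tubular neighborhood theorem, for small $c_0$ the nearest-point map $\pi_i$ onto $S_i$ is well defined and $C^1$ on the \emph{tube} $\{d_i<c_0\rho_{i-1}\}$. There,
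\begin{equation}\label{eq:tube}
q_i(x):=x-\pi_i(x)=\nabla(d_i^2/2)(x),\qquad Dq_i(x)=N_{\pi_i(x)}+O(d_i/\rho_{i-1}).
\end{equation}

\subsection{Moving finitely many points}

\begin{lemma}\label{lem:motion}
For every $k$ there is a constant $C$ such that any points $x_1,\dots,x_k\in Q$ admit velocities $\dot x_a\in T_{x_a}$ with
\[
|\dot x_a-\dot x_{a'}-h(x_a-x_{a'})|\le C|x_a-x_{a'}|,\qquad
|Df(x_a)\dot x_a-h(f(x_a))|\le C|f(x_a)| .
\]
\end{lemma}

\begin{proof}
We may fix the stratum of each point.
Let $Z$ be the set of vectors $z=\big((x_a)_a,(x_a-x_{a'})_{a,a'},(f(x_a))_a\big)$ obtained as the points range over these strata.
It is bounded, definable, and open in its closure.
Apply (F4) to $\overline Z$, and cover the source of $\pi$ by finitely many compact sets, each contained in a chart of the stated kind.

Given $z\in Z$, take a preimage with coordinates $s$, and set $\dot s_l=h(s_l)$.
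The curve $t\mapsto\pi(s+t\dot s)$ stays in $Z$ for small $|t|$. Let $\dot z$ be its velocity at $0$.
If $z_j=s^\alpha U(s)\ne0$, then
\[
\dot z_j=z_j\Big(\sum_l\alpha_l\log(1/|s_l|)+O(1)\Big)=h(z_j)+O(|z_j|).
\]
If $z_j=0$, this coordinate vanishes along the whole curve, so the same estimate holds.
For a vector $w$, applying $h$ to each coordinate gives $h(w)+O(|w|)$.
The first block of $\dot z$ therefore provides the required velocities.
\end{proof}

\section{Construction of the potential}\label{app:pot}

We now prove Proposition~\ref{prop:euler}.
All constants are independent of $\varrho$, of $r$ and of the points considered.
We often use that $s\log(1/s)$ is bounded for $s$ in bounded intervals.

\subsection{A model potential}
If $\rho_i(x)<\rho_{i-1}(x)$, choose a point $p_i(x)\in S_i$ nearest to $x$, and let $N_i(x)=N_{p_i(x)}$.
Otherwise let $N_i(x)=I$.
For $r\in(0,1]$ define
\[
\lambda_i(x,r)=\log\frac{\max\{\rho_{i-1}(x),r\}}{\max\{\rho_i(x),r\}},\qquad
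A(x,r)=\sum_{i=1}^m\lambda_i(x,r)N_i(x).
\]
The weights are non-negative, and their sum telescopes.
It is at most $\log(1/r)$, with equality for $x\in Q$.
In particular $0\preceq A(x,r)\preceq\log(1/r)I$.

\begin{lemma}\label{lem:model}
There is a compactly supported $C^1$ function $\Psi$ such that
\[
\nabla\Psi(x+z)-\nabla\Psi(x)=A(x,r)z+O(r)\qquad(x\in\R^d,\ |z|\le r\le1).
\]
\end{lemma}

\begin{proof}
Let $\tilde\rho\asymp\rho_{i-1}$ be a regularized distance \cite[Chapter VI]{Ste}.
It is smooth off $F_{i-1}$, with $|\nabla\tilde\rho|\le C$ and $|\nabla^2\tilde\rho|\le C/\rho_{i-1}$.
Let $\Lambda$ be smooth, with $\Lambda(s)=0$ for $s\le s_0$ and $\Lambda(s)=\log s$ for $s\ge2s_0$. Define
\[
\Psi_i=\tfrac12d_i^2\,\Lambda(\tilde\rho/d_i)\quad\text{off }F_i,\qquad\Psi_i=0\quad\text{on }F_i .
\]
We take $s_0$ so large that $\Psi_i=0$ wherever $d_i\ge c_0\rho_{i-1}/2$.

Write $\lambda=\log(\rho_{i-1}/\rho_i)$.
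In the tube we have $d_i=\rho_i$.
There the factor $\Lambda(\tilde\rho/d_i)$ equals $\lambda+O(1)$, and its first and second derivatives are $O(1/d_i)$ and $O(1/d_i^2)$.
So \eqref{eq:tube} gives, in the tube minus $S_i$,
\begin{equation}\label{eq:model}
\nabla\Psi_i=\lambda q_i+O(\rho_i),\qquad\nabla^2\Psi_i=\lambda N_i+O(1).
\end{equation}
Outside the tube $\lambda=O(1)$, so the second formula holds everywhere off $F_i$.
It also follows that $\Psi_i$ is $C^1$ on $\R^d$, with $\nabla\Psi_i=0$ on $F_i$ and $|\nabla\Psi_i|\le C\rho_{i-1}$.

We claim that $\nabla\Psi_i(x+z)-\nabla\Psi_i(x)=\lambda_i(x,r)N_i(x)z+O(r)$.
Then $\Psi=\sum_i\Psi_i$ proves the lemma.
Let $c_1=c_0/10$, and evaluate $\rho_i$ and $\rho_{i-1}$ at $x$.

\emph{Case 1: $r\ge c_1\rho_{i-1}$.}
Both gradients are $O(r)$, and $\lambda_i(x,r)=O(1)$.

\emph{Case 2: $r<c_1\rho_{i-1}$ and $r\le\rho_i/2$.}
On the segment $[x,x+z]$ we have $\lambda=\lambda_i(x,r)+O(1)$.
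If $\rho_i\ge c_1\rho_{i-1}$, this is bounded.
Otherwise the segment lies in the tube, and by \eqref{eq:curv} the matrix $N_i$ varies along it by $O(\rho_i/\rho_{i-1})$.
Either way, $\nabla^2\Psi_i=\lambda_i(x,r)N_i(x)+O(1)$ on the segment, and we integrate.

\emph{Case 3: $\rho_i/2<r<c_1\rho_{i-1}$.}
The segment lies in the tube, and $|q_i|\le3r$ on it.
By \eqref{eq:model}, $\nabla\Psi_i=\log(\rho_{i-1}/r)\,q_i+O(r)$ at both endpoints.
By \eqref{eq:curv} and \eqref{eq:tube}, $q_i(x+z)-q_i(x)=N_i(x)z+O(r^2/\rho_{i-1})$.
Since $\lambda_i(x,r)=\log(\rho_{i-1}/r)+O(1)$, the claim follows.
\end{proof}

Call a compactly supported $C^1$ function \emph{admissible} if it satisfies \eqref{eq:size} and \eqref{eq:incr} with the matrices $A(x,r)$ above.
The function $\Psi-\Psi*\varphi_\varrho$ is admissible.
Indeed, as in \eqref{eq:moll}, its gradient is $O(\varrho)$, and $|\nabla^2(\Psi*\varphi_\varrho)|\le CL$.

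\subsection{Comparison along chains}
Let $y\in S_i$ and $r\le\rho(y)$. The weights sum to $\log(1/r)$, so
\begin{equation}\label{eq:A}
A(y,r)=\log(1/r)I-\Pi(y)-\log(\rho(y)/r)P_y,
\end{equation}
where
\[
\Pi(y)=\sum_{j<i}\log\frac{\rho_{j-1}(y)}{\rho_j(y)}\,\big(I-N_j(y)\big).
\]
The matrix $\Pi(y)$ may be large, but it is almost tangent:
\begin{equation}\label{eq:Pi}
|N_x\Pi(y)|=|\Pi(y)N_x|\le C\qquad\text{for }x\in Q,\ |x-y|\le\rho(y).
\end{equation}
To see this, evaluate all $\rho_j$ at $y$. The terms with $\rho_j>\rho_{j-1}/2$ are bounded.
For the others, $|x-p_j(y)|\le2\rho_j$ and $\rho(p_j(y))\ge\rho_{j-1}/2$.
So \eqref{eq:angle} gives $|N_x(I-N_j(y))|\le C\rho_j/\rho_{j-1}$, which offsets the logarithm.

A \emph{chain} of $y$ is a sequence $y=y_0,y_1,\dots,y_k\in S_1$ such that, if $y_j\in S_l$ and $j<k$, then $y_{j+1}$ is a point of $F_{l-1}$ nearest to $y_j$.
Thus $k<m$ and $|y_j-y_{j+1}|=\rho(y_j)$.

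\begin{lemma}\label{lem:chain}
Let $\psi$ be admissible, with $\nabla\psi(x)\in T_x$ for all $x\in F_{i-1}$.
Let $y\in S_i$, and apply Lemma~\ref{lem:motion} to at most $m+1$ points that include a chain of $y$.
Then there is a tangent field $g$ with $\|g\|\le CL$ and
\[
|\nabla\psi(y)-\dot y-g(y)|\le CL\rho(y).
\]
If also $\nabla\psi(y)\in T_y$, we can arrange that $\nabla\psi(y)=\dot y+g(y)$.
\end{lemma}

\begin{proof}
The second assertion follows from the first: the error is then a tangent vector, and (S2) removes it at a cost $CL$ in $\|g\|$.
We prove the first by induction on the length of the chain.
If $y\in S_1$, then $\dot y=0$ and $\rho(y)=1$, so $g=0$ works.

Otherwise $y_1\in F_{i-1}$, and induction gives $g$ with $\nabla\psi(y_1)=\dot y_1+g(y_1)$.
Put $r=\rho(y)=|y-y_1|$.
Since $y_1$ minimizes the distance to $y$ within its stratum, $y-y_1=N_{y_1}(y-y_1)$.
Hence \eqref{eq:incr}, \eqref{eq:A} and \eqref{eq:Pi} give
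\[
\nabla\psi(y)-\nabla\psi(y_1)=h(y-y_1)+O(Lr)=\dot y-\dot y_1+O(Lr).
\]
As $g(y)-g(y_1)=O(Lr)$, the claim follows.
\end{proof}

\subsection{Making the gradient tangent}

\begin{lemma}\label{lem:correct}
If some admissible $\psi$ has $\nabla\psi(x)\in T_x$ on $F_{i-1}$, then some admissible function has this property on $F_i$.
\end{lemma}

\begin{proof}
For $y\in S_i$ let $\zeta(y)=N_y\nabla\psi(y)$. By Lemma~\ref{lem:chain} and \eqref{eq:size},
\begin{equation}\label{eq:zeta}
|\zeta(y)|\le CL\min\{\rho(y),\varrho\}.
\end{equation}
We show that $\zeta$ is $CL$-Lipschitz.
Let $y,y'\in S_i$, $z=y'-y$ and $r=|z|$.
If $r\ge\rho(y)$, then \eqref{eq:zeta} suffices.
Otherwise, apply Lemma~\ref{lem:chain} to a chain of $y$ together with $y'$, and put
\[
e=\nabla\psi(y)-\dot y-g(y),\qquad e'=\nabla\psi(y')-\dot y'-g(y').
\]
Then $\zeta(y)=N_ye$, $\zeta(y')=N_{y'}e'$ and $|e|\le CL\rho(y)$.
By \eqref{eq:incr}, \eqref{eq:A} and Lemma~\ref{lem:motion},
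\[
e'-e=-\Pi(y)z-\log(\rho(y)/r)P_yz+O(Lr).
\]
So \eqref{eq:Pi} and \eqref{eq:angle} give $N_{y'}(e'-e)=O(Lr)$.
By \eqref{eq:curv} we also have $(N_{y'}-N_y)e=O(Lr)$.
This proves the Lipschitz bound.
In addition, \eqref{eq:curv} and \eqref{eq:zeta} give $|\ip{\zeta(y)}{z}|\le|\zeta(y)|\,|N_yz|\le CLr^2$.

Extend $\zeta$ by zero to the closed set $F=F_i\cup\{d_i\ge\varrho\}$.
By \eqref{eq:zeta}, $|\zeta(y)|\le CL\dist(y,F\setminus S_i)$ on $S_i$.
Hence (F6) applies with $M=CL$.
The resulting function $\chi$ has compact support, and $\nabla\chi$ is $CL$-Lipschitz.
Every point is within $\varrho$ of $F$, so $|\nabla\chi|\le CL\varrho$.
Thus $\psi-\chi$ is admissible.
Its gradient is unchanged on $F_{i-1}$ and tangent on $S_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
Start from $\Psi-\Psi*\varphi_\varrho$ and apply Lemma~\ref{lem:correct} for $i=1,\dots,m$.
This gives an admissible $\psi$ whose gradient is tangent on $Q$.
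For $x\in Q$, Lemma~\ref{lem:chain} yields $\nabla\psi(x)=\dot x+g(x)$ with $\|g\|\le CL$.
By Lemma~\ref{lem:motion}, for every $v\in\partial f(x)$,
\[
\ip{\nabla\psi(x)}{v}=Df(x)\dot x+Df(x)g(x)=h(f(x))+O(L|f(x)|).\qedhere
\]
\end{proof}

\section{Acceleration}\label{app:nag}

We prove Theorem~\ref{thm:nag}. Put
\[
u_n=x_{n+1}-x_n,\quad g_n=\nabla f(y_n),\quad H_n=\nabla^2f(y_n),\quad a_n=1-\beta_{n+1},\quad K_n=\frac{|u_n|^2}{2\gamma}.
\]
Then \eqref{NAG} reads
\begin{equation}\label{eq:sys}
y_{n+1}-y_n=(1-a_n)u_n-\gamma g_n,\qquad u_{n+1}=(1-a_n)u_n-\gamma g_{n+1}.
\end{equation}
Let $Q$ be a closed ball containing all points within distance $3$ of $\{f\le f(x_1)+\eta\}$.

\subsection{A decreasing energy}
Without convexity, $f(y_n)+K_n$ need not decrease.
We correct it in the manner of backward error analysis \cite{HLW}, and we use the damping produced by Nesterov's gradient correction \cite{SDJS}.
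For a constant $C_1$, let
\[
E_n=f(y_n)+K_n+\tfrac12\ip{g_n}{u_n}+\tfrac1{12}H_n[u_n,u_n]-\tfrac\gamma6|g_n|^2-C_1|u_n|^2\ip{y_n}{u_n}.
\]

\begin{lemma}\label{lem:energy}
There are $C_1$ and $C$, depending only on $f$ and $Q$, such that if $\gamma\le1$, $y_n,y_{n+1}\in Q$ and $|u_n|\le1$, then
\[
E_{n+1}-E_n\le-a_n(2-4a_n-C\gamma)K_n-\gamma\big(\tfrac18-C\gamma\big)\big(|g_n|^2+|g_{n+1}|^2\big).
\]
\end{lemma}

\begin{proof}
Drop the index $n$, and use primes for $n+1$.
Let $s=y'-y$ and $S=|g|^2+|g'|^2$.
Write $\approx$ for equality up to $O(a|u|^2+\gamma^2S+|u|^4)$.
This error absorbs $\gamma\sqrt S|u|^2$ and $a\gamma\sqrt S|u|$.
Both $s-u$ and $u'-u$ are $O(a|u|+\gamma\sqrt S)$.

Let $R=f(y')-f(y)-\frac12\ip{g+g'}{s}$.
By \eqref{eq:sys}, the increment of the first three terms of $E$ is exactly
\[
-a(2-a)K-\tfrac\gamma2\ip{g}{g+g'}-\tfrac a2\ip gu+R .
\]
The corrected trapezoidal rule gives
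\[
R=-\tfrac1{12}(H'-H)[s,s]+O(|s|^4)\approx-\tfrac1{12}(H'-H)[u,u].
\]
Since $H'u=g'-g+O(|s|^2+|s-u|)$, we also have
\[
H'[u',u']-H[u,u]\approx(H'-H)[u,u]-2\gamma\ip{g'}{H'u}\approx(H'-H)[u,u]-2\gamma\ip{g'}{g'-g}.
\]
So the increment of the first five terms of $E$ is
\[
\approx-a(2-a)K-\tfrac a2\ip gu-\tfrac\gamma3\big(|g|^2+\ip g{g'}+|g'|^2\big).
\]
The last bracket is at least $S/2$, and $\frac a2|g||u|\le\frac\gamma{24}S+3a^2K$.
Finally,
\[
|u'|^2\ip{y'}{u'}-|u|^2\ip yu=|u|^4+O\big(a|u|^2+\gamma\sqrt S|u|^2+\gamma^2S\big)
\ge\tfrac12|u|^4-C(a|u|^2+\gamma^2S).
\]
For $C_1$ large, the last term of $E$ therefore absorbs all errors of order $|u|^4$.
The remaining errors are $O(\gamma aK+\gamma^2S)$.
\end{proof}

\subsection{Boundedness}
If $y_n\in Q$ and $|u_n|\le2$, two applications of Young's inequality give
\begin{equation}\label{eq:close}
|E_n-f(y_n)-K_n|\le C\gamma K_n+\min\big\{|g_n|^2,\ \tfrac14K_n+\gamma|g_n|^2\big\}.
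\end{equation}
Choose $n_0$ with $a_n\le1/4$ for all $n\ge n_0$.
For $n\le n_0$ we have $u_n=O(\gamma)$ and $y_n=x_1+O(\gamma)$, so $E_{n_0}\le f(x_1)+C\gamma$.

We claim that, for small $\gamma$ and all $n\ge n_0$,
\[
f(y_n)\le f(x_1)+\eta,\qquad|u_n|\le1,\qquad E_n\le E_{n_0}.
\]
Suppose this holds at $n$.
Then $y_{n+1}\in Q$ and $|u_{n+1}|\le2$, and Lemma~\ref{lem:energy} gives $E_{n+1}\le E_n$.
By \eqref{eq:close}, $f(y_{n+1})+\frac12K_{n+1}\le f(x_1)+C\gamma$.
Hence $f(y_{n+1})\le f(x_1)+\eta$ and $|u_{n+1}|^2\le C\gamma\le1$, which proves the claim.

Thus $E_n$ decreases, for $n\ge n_0$, to a finite limit $b$.
Put $e_n=E_n-b\ge0$ and $\Delta_n=f(y_n)-b$.
Fix $\alpha'\in(2,\alpha)$ and a small $\delta>0$, to be chosen in terms of $\alpha$ and $\alpha'$ only.
For small $\gamma$ and all large $n$, Lemma~\ref{lem:energy} and \eqref{eq:close} give
\begin{equation}\label{eq:diss}
e_n-e_{n+1}\ge\frac{2\alpha(1-\delta)}{n}K_n+\frac{\gamma}{16}|g_n|^2,
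\qquad|e_n-\Delta_n-K_n|\le\delta K_n+|g_n|^2 .
\end{equation}
This is the last restriction on $\gamma$.
From now on $C$ may depend on $\gamma$, $\delta$ and $b$, while the constants in $O(\delta)$ depend only on $\alpha$.

\subsection{The virial estimate}

\begin{lemma}\label{lem:field}
There is $\kappa\in(0,1/4)$ such that, for every small $\eps>0$, there is a $(\frac12+\delta)$-Lipschitz field $\xi$ with $|\xi|\le\eps^\kappa$ and
\[
\ip{\xi}{\nabla f}\ge\min\{f-b,\eps\}-\delta\big(|f-b|+\eps+|\nabla f|^2\big)\qquad\text{on }Q.
\]
\end{lemma}

\begin{proof}
Let $\ell=\log(1/\eps)$.
Apply Proposition~\ref{prop:euler} with $\varrho=\eps^\kappa$, so that $L=\kappa\ell$, and set $\xi=\nabla\psi_{\sqrt\eps}/\ell$.
By \eqref{eq:euler} and \eqref{eq:moll}, we have $|\xi|\le C\kappa\eps^\kappa$, $|D\xi|\le\frac12+C\kappa$, and
\[
\ip\xi{\nabla f}\ge h(f-b)/\ell-C\kappa\big(|f-b|+\sqrt\eps\,|\nabla f|\big).
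\]
For $s$ in a bounded interval, $h(s)\ge\ell\min\{s,\eps\}-\eps-C|s|$.
This is clear for $0\le s\le\eps$.
For $s<0$ it follows from $|s|\log(\eps/|s|)\le\eps$.
For $s>\eps$ it holds because $h(s)+Cs$ is increasing on the positive part of the interval.
Now choose $\kappa$ small, and then $\eps$ small.
\end{proof}

\begin{lemma}\label{lem:dich}
Let $N$ be large, $m=\lceil\delta N\rceil$ and $M=N+m$.
Then $e_M\le(N/M)^{\alpha'}e_N$ or $e_N\le CN^{-2/(1-2\kappa)}$.
\end{lemma}

\begin{proof}
Put $\eps=e_N$, and suppose that the first alternative fails.
Then $\eps>0$ and $e_N-e_M\le\alpha'\eps m/N$.
In particular, $e_n\ge(1-O(\delta))\eps$ for $N\le n\le M$.
Denote averages over $N\le n<M$ by bars.
Summing \eqref{eq:diss} gives
\begin{equation}\label{eq:avg}
2\overline K\le\big(\alpha'/\alpha+O(\delta)\big)\eps,\qquad
\overline{|g|^2}\le C\eps/N,\qquad\overline{|u|}\le C\sqrt\eps .
\end{equation}

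Take $\xi$ from Lemma~\ref{lem:field}, and write $\xi_n=\xi(y_n)$.
By \eqref{eq:diss}, for $n\ge N$ we have $\min\{\Delta_n,\eps\}\ge e_n-(1+\delta)K_n-|g_n|^2$ and $|\Delta_n|\le\eps+2K_n+|g_n|^2$. Hence
\begin{equation}\label{eq:low}
\ip{\xi_n}{g_n}\ge e_n-2\delta\eps-(1+3\delta)K_n-3|g_n|^2 .
\end{equation}
On the other hand, let $J_n=\ip{\xi_n}{u_n}/\gamma$. By \eqref{eq:sys},
\begin{align*}
\ip{\xi_{n+1}}{g_{n+1}}
&=J_n-J_{n+1}+\gamma^{-1}\ip{\xi_{n+1}-\xi_n}{u_n}-\gamma^{-1}a_n\ip{\xi_{n+1}}{u_n}\\
&\le J_n-J_{n+1}+(1+2\delta)K_n+|g_n||u_n|+C\eps^\kappa|u_n|/N .
\end{align*}
Multiply by the weight
\[
\omega_n=\min\Big\{1,\ \frac{n-N}{\delta m},\ \frac{M-1-n}{\delta m}\Big\}
\]
and average over $N\le n<M$.
The weight vanishes at both ends, and $\overline\omega\ge1-O(\delta)$.
After summation by parts, the terms in $J$ contribute at most $\overline{|J|}/(\delta m)\le C\eps^{\kappa+1/2}/N$.
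By \eqref{eq:avg}, $\overline{|g|^2}$ and $\overline{|g||u|}$ are at most $\delta\eps$ for large $N$.
Together with \eqref{eq:low}, this gives
\[
(1-O(\delta))\eps\le2\overline K+C\eps^{\kappa+1/2}/N .
\]
Using \eqref{eq:avg} once more, we get $(1-\alpha'/\alpha-O(\delta))\eps\le C\eps^{\kappa+1/2}/N$.
We choose $\delta$ so that the factor on the left is positive. Then $\eps^{1/2-\kappa}\le C/N$.
\end{proof}

\subsection{Putting the estimates together}

\begin{proof}[Proof of Theorem~\ref{thm:nag}]
Let $\mu=\min\{\alpha',2/(1-2\kappa)\}>2$.
Take $N_0$ large, and set $N_{j+1}=N_j+\lceil\delta N_j\rceil$.
Lemma~\ref{lem:dich} and the monotonicity of $e_n$ give
\[
N_{j+1}^\mu e_{N_{j+1}}\le\max\{N_j^\mu e_{N_j},\,C\}.
\]
Therefore $e_n=O(n^{-\mu})$.
By \eqref{eq:diss}, $\sum_{k\ge n}|g_k|^2=O(n^{-\mu})$ and $\sum_{k=n}^{2n}K_k=O(n^{1-\mu})$.
The Cauchy--Schwarz inequality then gives $\sum_{k=n}^{2n}|u_k|=O(n^{1-\mu/2})$.

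Summing over dyadic blocks, we see that $(x_n)$ has finite length and converges to some $x_\infty$ at the stated rate.
Since $u_n\to0$ and $g_n\to0$, the point $x_\infty$ is critical and $f(x_\infty)=b$.
Finally, a gradient step with small $\gamma$ does not increase $f$, so \eqref{eq:diss} yields
\[
f(x_{n+1})-b\le\Delta_n\le e_n+|g_n|^2=O(n^{-\mu}).\qedhere
\]
\end{proof}

\end{document}
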